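\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\stmt}[2]{\par\vspace{2ex}\noindent\textsc{#1.} {\itshape #2}\par\vspace{2ex}}
\newcommand{\prf}{\noindent\textsc{Proof.} }
\newcommand{\eop}{\hfill$\dashv$\par\vspace{2ex}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\low}[1]{[\![\,#1\,]\!]}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{s^{O(1)}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Rectangular Grids and the Size of Frege Refutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent This paper proves a nearly quadratic lower bound for
Frege refutations of sets of clauses of bounded width. In every
Frege system whose connectives are among negation, conjunction,
disjunction and implication, with no restriction on depth or on
the reuse of lines, refutations of size $\Omega(n^2/\log^2n)$ are
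needed for random 3-CNFs with $n$ letters and linearly many
clauses, and for the Tseitin contradictions on expanders with $n$
edges. Only linear bounds were known for clauses of bounded width.
For the Tseitin contradictions the new bound is optimal up to a
factor $O(\log^3n)$. Moreover, a refutation that holds at most
$n^{2-\gamma}$ symbols in memory, or is tree-like with lines of at
most that size, has $\exp(\Omega(n^{\gamma/2}))$ steps.

These results follow from a general inequality between Frege
refutations and sum-of-squares degree. Its proof is phrased in terms of the
rectangular grids that Do\v sen and Petri\'c introduced for
intermutation. Every formula is drawn twice, once with cells of
equal area and once with sides that are vectors. Comparing the two
drawings gives estimates that do not depend on the depth of the
formula.
\end{abstract}

\noindent{\small\emph{Keywords}: Frege systems, lower bounds,
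rectangular grids, intermutation, sum of squares, Tseitin
contradictions, random formulae}

\section{Introduction}

A \emph{Frege refutation} of a set $\Gamma$ of clauses is a
derivation of $\bot$ from $\Gamma$ in a calculus given by finitely
many schematic rules (see \cite{CR79}). Our connectives are
$\neg$, $\wedge$, $\vee$ and $\to$. Formulae may have any depth,
and a line may be used any number of times. The known lower bounds
on the size of such derivations count the subformulae that a
derivation must take apart (see \cite{B95} and \cite{K95}, Chapter
13). This gives a quadratic bound for deeply nested tautologies,
like $\neg\neg\ldots\neg\neg\top$. For clauses of bounded width it
gives only a linear bound. Finding a superlinear bound for CNFs is
one of the open problems about strong proof systems listed in
\cite{R21}.

We solve this problem for Frege systems with the connectives
above. If $\Gamma$ has bounded width and has no sum-of-squares
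refutation of degree $d$, then we show that every Frege refutation
of $\Gamma$ has size
\[
\Omega(d^2/\log^2d).
\]
By results of Grigoriev \cite{G01} and Schoenebeck \cite{S08}, one
may take $d$ linear in the size $n$ of $\Gamma$ for Tseitin
contradictions on expanders and for random 3-CNFs of constant
density. The ensuing bound $\Omega(n^2/\log^2n)$ is a counterpart
for proofs of Khrapchenko's quadratic bound for formulae
\cite{Kh71}. We obtain it from a trade-off. A refutation with
$\ell$ steps that holds at most $s$ symbols in memory, or is
tree-like with lines of size at most $s$, satisfies
\[
d=O(\sqrt{s}\,\log(s\ell)).
\]

The closest earlier result is that of de Rezende, Engstr\"om,
Ghannane and Risse \cite{REGR26}, who prove superpolynomial bounds
on the length of tree-like Frege refutations with bounded line
size. Their bounds hold even for semantic inferences, and so, as
they point out, the lines must be smaller than the CNF refuted.
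Our argument uses the schematic form of the rules. It allows lines
whose size is almost the square of the size of the CNF, and this
is why it yields a bound for unrestricted refutations. Bounds in
terms of line size for systems of small depth are in \cite{PRT21}.

We draw formulae as in the paper \cite{DP} of Do\v
sen and Petri\'c, which proves coherence for categories with the
\emph{intermutation} arrows
\[
(A\wedge B)\vee(C\wedge D)\to(A\vee C)\wedge(B\vee D).
\]
There a formula is drawn as a dissected rectangle, with vertical
cuts for $\wedge$ and horizontal cuts for $\vee$, and the cuts are
allowed to slide. The source and the target of intermutation then
have the same cells, and questions about formulae of arbitrary
depth become questions about cells and borders. We use such
drawings for a quantitative purpose. An estimate proved by
induction on a formula usually loses a factor at every level. An
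estimate proved by adding up the areas of the cells does not.

Several other ideas are borrowed too. The reading of dissected
rectangles as electrical networks is in \cite{BSST40}, our Area
Lemma is a case of Tellegen's theorem \cite{T52}, and networks
with matrix resistances are studied in \cite{AD69}. That formulae
of size $s$ are approximated by polynomials of degree $O(\sqrt s)$
is known from quantum query algorithms (see \cite{ACRSZ10} and
\cite{Re11}). Jeffery and Kimmel \cite{JK17} obtain the query
bound from the effective resistance of a weighted series-parallel
network, and our first drawing plays the role of their weights.
The conjugation in Section~4 is the device of Combes and Thomas
\cite{CT73}. The general plan of evaluating the lines of a proof
in a structure that is only locally Boolean is formulated in
\cite{K95a}.

Approximation by polynomials does not in itself give a bound for
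proofs. The conjunction of the clauses of $\Gamma$ is a small
formula, and it is perfectly approximated by the polynomial 0. We
need an evaluation under which this conjunction is true, while
all instances of the rules remain sound. The construction of such
an evaluation is the new part of this paper.

We do not obtain a superquadratic bound. Our theorems also do not
cover systems with equivalence or exclusive disjunction as a
primitive connective. For those systems the inequality with
sum-of-squares degree is false (see Section~8).

The paper is organized as follows. Section~2 fixes terminology.
Section~3 gives two identities for rectangular grids. In Section~4
we assign an operator to every formula, and show with the grids
that these operators almost commute. In Section~5 we compare the
two drawings of a formula, and find that its operator behaves as
if it had only very small and very large values. In Section~6 this
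is turned into a notion of truth. Section~7 contains the general
theorems, and Section~8 the applications, together with an upper
bound that nearly matches them.

\section{Frege systems and pseudo-expectations}

This section collects definitions and the one result we import.

An \emph{atom} is a letter or one of the constants $\top$ and
$\bot$. A \emph{literal} is an atom or a negated atom.
\emph{Formulae} are built from atoms with $\neg$, $\wedge$ and
$\vee$, and $A\to B$ is read as $\neg A\vee B$. The \emph{size}
$|A|$ is the number of occurrences of atoms in $A$. It is not
changed by the elimination of $\to$, and it is at most the number
of symbols of $A$. A \emph{clause} is a disjunction of letters and
negated letters. A set $\Gamma$ of clauses has \emph{width} $k$
when its members have size at most~$k$.

A \emph{rule} is a figure $A_1,\ldots,A_j\,/\,B$, with $j\geq0$,
such that every assignment that satisfies the premises $A_i$
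satisfies $B$. Its \emph{instances} are obtained by substituting
formulae for letters. A \emph{Frege system} is a finite set of
rules. Completeness will be needed only for the upper bound of
Section~8.

A \emph{refutation} of $\Gamma$ is a sequence of formulae, called
\emph{lines}, that ends with $\bot$, and in which every line is in
$\Gamma$ or follows from earlier lines by an instance of a rule.
(To a system without $\bot$ we add the rule $p,\neg p\,/\,\bot$.)
Its \emph{length} is the number of lines, and its \emph{size} is
the sum of their sizes. It is \emph{tree-like} when every line is
used at most once as a premise. Letters foreign to $\Gamma$ can be
replaced by $\top$, so we assume there are none.

A \emph{refutation in space $s$ with $\ell$ steps} (cf.\
\cite{ABRW02}) is a sequence $M_0,\ldots,M_\ell$ of sets of
formulae, each of total size at most $s$, with $M_0$ empty and
$\bot\in M_\ell$. A step adds a clause of $\Gamma$, or adds the
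conclusion of an instance of a rule whose premises are present, or
deletes a formula.

Let $\Gamma$ have width $k$ and $n$ letters. We identify the
letters with the coordinate functions on $\{0,1\}^n$, and $\top$
and $\bot$ with 1 and 0. Let $\cP_j$ be the space of functions on
$\{0,1\}^n$ given by real polynomials of degree at most $j$. For a
clause $C$, let $f_C\in\cP_k$ be the indicator of the assignments
that falsify $C$. For $d>k$, a \emph{pseudo-expectation of order
$d$} for $\Gamma$ is a linear map $E\colon\cP_{2d+2}\to\mathbb R$
such that
\[
E(1)=1,\qquad E(f^2)\geq0\ \text{ for }f\in\cP_{d+1},\qquad
E(f_C)=0\ \text{ for }C\in\Gamma.
\]
By the usual duality, such a map exists whenever $\Gamma$ has no
sum-of-squares refutation of degree $2d+2$. We work only with $E$.

The \emph{Tseitin contradiction} of a graph, whose vertices carry
charges 0 or 1 with odd sum, has a letter for every edge. Its
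clauses say that the sum modulo 2 of the edges at each vertex is
the charge of that vertex. By \emph{expanders} we mean a family of
graphs of bounded degree for which there is an $a>0$ such that at
least $a|U|$ edges leave every set $U$ of at most half of the
vertices. The first part of the next theorem is from \cite{G01}
and the second from \cite{S08} (see also \cite{KMOW17}).

\stmt{Degree Theorem}{The Tseitin contradictions on expanders with
$n$ edges have pseudo-expectations of order $\Omega(n)$. For every
constant $\kappa$, a set of $\lfloor\kappa n\rfloor$ independent
uniformly random clauses of size 3 in $n$ letters has a
pseudo-expectation of order $\Omega(n)$ with probability tending
to 1.}

\section{Rectangular grids}

In this section $A$ is built from literals with $\wedge$ and
$\vee$, and subformulae are understood as occurrences.

In the \emph{rectangular grid} of $A$ (see \cite{DP}, Section~8)
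every subformula has a rectangle. The rectangle of $B\wedge C$ is
made of those of $B$ and $C$ placed side by side. The rectangle of
$B\vee C$ is made of them placed one above the other. The
rectangles of the literals are the \emph{cells}, and $\sum_a$
denotes summation over the cells.

We let the sides of rectangles be elements of a real vector space.
A \emph{system of widths} $u$ and a \emph{system of heights} $v$
assign vectors $u_G$ and $v_G$ to the subformulae $G$ of $A$ so
that
\[
\begin{array}{lll}
u_G=u_B+u_C,\quad & v_G=v_B=v_C\quad & \text{if $G$ is $B\wedge C$},\\[.5ex]
u_G=u_B=u_C, & v_G=v_B+v_C & \text{if $G$ is $B\vee C$}.
\end{array}
\]
The conditions on $u$ and on $v$ are independent of each other.
The vector $u_G$ is the sum of the widths of the cells along the
top border of $G$, and $v_G$ is the sum of the heights of the
cells along its left border. (These borders are the sequences
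$T(G)$ and $L(G)$ of \cite{DP}, Section~10.)

\stmt{Area Lemma}{For every system of widths $u$, system of
heights $v$ and bilinear form $\beta$ we have
$\beta(u_A,v_A)=\sum_a\beta(u_a,v_a)$.}

\prf For both connectives, bilinearity gives
$\beta(u_G,v_G)=\beta(u_B,v_B)+\beta(u_C,v_C)$. \eop

For four cells that meet in a crossing, the source and the target
of intermutation correspond to computing this sum by rows and by
columns.

The \emph{even drawing} of $A$ is obtained by drawing $A$ in a
square, and sliding the cuts until all the cells have area 1.
Formally, its widths $w_G$ and heights $h_G$ are the positive
numbers determined, from $A$ downwards, by
\[
w_A=h_A=\sqrt{|A|},\qquad w_Gh_G=|G|.
\]
They all lie between $|A|^{-1/2}$ and $|A|^{1/2}$. For example,
the even drawing of $p\wedge(q\vee(r\wedge t))$ is
\begin{center}
\begin{picture}(72,76)
\put(0,2){\line(1,0){72}}\put(0,74){\line(1,0){72}}
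\put(0,2){\line(0,1){72}}\put(72,2){\line(0,1){72}}
\put(18,2){\line(0,1){72}}\put(18,50){\line(1,0){54}}
\put(45,2){\line(0,1){48}}
\put(9,38){\makebox(0,0){$p$}}\put(45,62){\makebox(0,0){$q$}}
\put(31,26){\makebox(0,0){$r$}}\put(59,26){\makebox(0,0){$t$}}
\end{picture}
\end{center}
Our second identity compares the even drawing with any other.

\stmt{Comparison Lemma}{For systems of widths $u$ and heights $v$
in a Euclidean space,
\begin{align*}
\sum_a\bigl(w_a\|v_a\|^2+h_a\|u_a\|^2\bigr)
={}&\sqrt{|A|}\,\bigl(\|v_A\|^2+\|u_A\|^2\bigr)\\
&-2\sum_{G=B\vee C}w_G\ip{v_B}{v_C}
 -2\sum_{G=B\wedge C}h_G\ip{u_B}{u_C}.
\end{align*}}

\prf Put $e_G=w_G\|v_G\|^2+h_G\|u_G\|^2$. Then $e_G-e_B-e_C$
equals $2w_G\ip{v_B}{v_C}$ if $G$ is $B\vee C$, and
$2h_G\ip{u_B}{u_C}$ if $G$ is $B\wedge C$. We add up these
equations. \eop

\section{The ratio of a formula}

In this and the next two sections we fix a pseudo-expectation $E$
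of order $d$ and a number $s\geq2$. \emph{All formulae are of size
at most $s$.} We put
\[
\lambda=10\sqrt s,\qquad \eta=\frac1{2\lambda},\qquad
\eps=e^{-\eta d}.
\]
The exponents in bounds written $\poly$ are absolute constants.

Let $H$ be the Euclidean space obtained from $\cP_d$, with the
form $\ip fg=E(fg)$, by factoring out the $f$ with $E(f^2)=0$. We
denote a function and its class by the same letter, except that
$\one$ is the unit vector given by the constant 1. Let $H_{\leq
j}$ be the image of $\cP_j$. Let $H_j$ be the orthogonal
complement of $H_{\leq j-1}$ in $H_{\leq j}$, with $H_0=H_{\leq0}$.
So $H=H_0\oplus\ldots\oplus H_d$.

For an atom $p$ we define the symmetric operator $X_p$ on $H$ by
$\ip f{X_pg}=E(fpg)$. This is well defined, by the Cauchy--Schwarz
inequality on $\cP_{d+1}$. Since $pf^2=(pf)^2$ and
$(1-p)f^2=((1-p)f)^2$, we have $0\leq X_p\leq I$. For
$g\in\cP_{d-1}$ we have $X_pg=pg$, and hence $\ip
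f{X_pX_qg}=E(fpqg)$. So, writing $[T,U]$ for $TU-UT$,
\begin{equation}\label{exact}
[X_p,X_q]\ \text{ and }\ X_p^2-X_p\ \text{ vanish on }H_{\leq d-1}.
\end{equation}
Moreover, $X_p$ maps $H_{\leq j}$ into $H_{\leq j+1}$ for $j<d$.
Being symmetric, it maps $H_j$ into $H_{j-1}\oplus H_j\oplus
H_{j+1}$, where missing summands are zero.

The \emph{ratio} $R_A$ of a formula $A$ is the positive definite
symmetric operator defined by
\begin{align*}
R_p&=\lambda^{-1}X_p+\lambda(I-X_p), &
\sqrt{|A\wedge B|}\,R_{A\wedge B}&=\sqrt{|A|}\,R_A+\sqrt{|B|}\,R_B,\\
R_{\neg A}&=R_A^{-1}, &
\sqrt{|A\vee B|}\,R_{A\vee B}^{-1}&=\sqrt{|A|}\,R_A^{-1}+\sqrt{|B|}\,R_B^{-1}.
\end{align*}
One should think of $R_A$ as width divided by height: true
formulae are narrow and false ones are flat. Size and ratio are
invariant under the De Morgan laws and double negation. So in
proving something about $R_A$ we may assume that negation occurs
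only in literals, and use the grid of $A$.

For a subformula $G$ of such an $A$ put $Z_G=\sqrt{w_G/h_G}\,R_G$.
Then $Z_A=R_A$, and $Z_a=w_aR_a$ for a cell $a$. From
$Z_G=\sqrt{|G|}\,R_G/h_G$ and $Z_G^{-1}=\sqrt{|G|}\,R_G^{-1}/w_G$
we obtain
\[
Z_{B\wedge C}=Z_B+Z_C,\qquad Z_{B\vee C}^{-1}=Z_B^{-1}+Z_C^{-1}.
\]
Hence for every $y\in H$ there are systems of widths $u$ and
heights $v$ in $H$ with
\[
v_A=y,\qquad u_G=Z_Gv_G\ \text{ for all }G.
\]
To construct them, we pass the height down at a conjunction and
the width down at a disjunction, and compute the other side from
$u_G=Z_Gv_G$. We call $(u,v)$ the \emph{drawing of $A$ of height
$y$}.

The equations (\ref{exact}) may fail in the top degree. To keep
away from that degree we use the operator $D$ that multiplies
$H_j$ by $e^{\eta j}$. Note that $D\one=\one$ and
$\|y\|\leq\|Dy\|$. For an operator $T$ we put
\[
T'=DTD^{-1},\qquad \|T\|_*=\max(\|T\|,\|T'\|),\qquad
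\low T=\|TD^{-1}\|.
\]
The norm $\|\cdot\|_*$ is submultiplicative, and
\begin{equation}\label{ideal}
\|Ty\|\leq\low T\,\|Dy\|,\qquad
\low{T_1TT_2}\leq\|T_1\|_*\,\low T\,\|T_2\|_*.
\end{equation}
If $T$ vanishes on $H_{\leq d-1}$, then $\low T\leq\eps\|T\|$.

For $K\geq1$, we call an operator $T$, not necessarily symmetric,
\emph{$K$-coercive} when $\|T\|\leq K$ and $\ip
y{Ty}\geq\|y\|^2/K$ for all $y$. Such a $T$ is invertible, we have
$\|T^{-1}\|\leq K$, and $T^{-1}$ is $K^3$-coercive.

\stmt{Atom Lemma}{For an atom $p$, the operators $R_p$ and $R_p'$
are $4\lambda$-coercive.}

\prf We have $R_p=\lambda^{-1}I+(\lambda-\lambda^{-1})Y$ for
$Y=I-X_p$, which settles the case of $R_p$. Write $Y=Y_-+Y_0+Y_+$,
where the summands map each $H_j$ into $H_{j-1}$, $H_j$ and
$H_{j+1}$ respectively. They have norm at most 1, and $Y_-$ is the
transpose of $Y_+$. Since $Y'=e^{-\eta}Y_-+Y_0+e^\eta Y_+$, we
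have $\|R_p'\|\leq4\lambda$ and
\[
\ip y{Y'y}=\cosh\eta\,\ip y{Yy}-(\cosh\eta-1)\ip y{Y_0y}
\geq-\eta^2\|y\|^2.
\]
So $\ip y{R_p'y}\geq(\lambda^{-1}-\lambda\eta^2)\|y\|^2
=\frac3{4\lambda}\|y\|^2$. \eop

The loss in this proof is of order $\eta^2$ rather than $\eta$,
and this is the source of the exponent 2 in our lower bounds. The
grid now carries coercivity from atoms to all formulae.

\stmt{Drawing Lemma}{The operators $R_A$ and $R_A'$ are
$\poly$-coercive. In the drawing of $A$ of height $y$, for every
subformula $G$,
\[
\|u_G\|,\|v_G\|\leq\poly\|y\|,\qquad
\|Du_G\|,\|Dv_G\|\leq\poly\|Dy\|.
\]}

\prf By the Atom Lemma there is a $K=\poly$ such that $Z_a$ and
$Z_a'$ are $K$-coercive for all cells $a$. The vectors $Du_G$ and
$Dv_G$ make systems of widths and heights, with $Du_G=Z_G'Dv_G$.
Let $t=(\sum_a\|Dv_a\|^2)^{1/2}$. Summing along borders gives
\[
\|Dv_G\|\leq\sqrt s\,t,\qquad \|Du_G\|\leq K\sqrt s\,t.
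\]
By the Area Lemma,
\[
t^2/K\leq\sum_a\ip{Du_a}{Dv_a}=\ip{Du_A}{Dy}\leq K\sqrt s\,t\,\|Dy\|.
\]
So $t\leq K^2\sqrt s\,\|Dy\|$. This bounds $Du_G$ and $Dv_G$, and
in particular $R_A'Dy=Du_A$. We also have
$\ip{R_A'Dy}{Dy}\geq t^2/K\geq\|Dy\|^2/(Ks)$. The remaining
assertions are proved in the same way with $I$ in place of $D$.
\eop

\stmt{Commutation Lemma}{For all formulae $A$ and $B$ we have
$\low{[R_A,R_B]}\leq\poly\eps$.}

\prf For atoms this follows from (\ref{exact}). It extends to
literals by (\ref{ideal}), the Atom Lemma and the equation
$[T,R^{-1}]=-R^{-1}[T,R]R^{-1}$.

Let $T$ be any operator, and let $(u,v)$ and $(\tilde u,\tilde v)$
be the drawings of $A$ of heights $y$ and $\tilde y$. Ratios are
symmetric, so two applications of the Area Lemma give
\begin{align*}
\ip{\tilde y}{[T,R_A]y}
&=\ip{\tilde v_A}{Tu_A}-\ip{\tilde u_A}{Tv_A}\\
&=\sum_a\bigl(\ip{\tilde v_a}{Tu_a}-\ip{\tilde u_a}{Tv_a}\bigr)
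=\sum_aw_a\ip{\tilde v_a}{[T,R_a]v_a}.
\end{align*}
By the Drawing Lemma, $\|\tilde v_a\|\leq\poly\|\tilde y\|$ and
$\|Dv_a\|\leq\poly\|Dy\|$. Therefore
\[
\low{[T,R_A]}\leq\poly\max_a\,\low{[T,R_a]}.
\]
Taking for $T$ the ratio of a literal, we obtain the lemma for a
literal and an arbitrary formula. Taking next $T=R_B$, we obtain
it in general. \eop

\section{The gap}

We show here that the ratio of a formula avoids intermediate
values, up to an error proportional to $\eps$. First we need to
know that the product of two ratios is nearly positive.

\stmt{Positivity Lemma}{For all formulae $A$ and $B$ and all
$y\in H$,
\[
\ip{R_Ay}{R_By}\geq-\poly\eps\|Dy\|^2.
\]}

\prf Let $R_A$ and $R_A'$ be $K$-coercive, with $K=\poly$, and put
$J=I-K^{-3}R_A$. For every $z$,
\[
\|Jz\|^2\leq(1-2K^{-4}+K^{-4})\|z\|^2,
\]
and the same holds for $J'$. So $\|J\|_*\leq\rho$ for
$\rho=1-K^{-4}/2$. In the expansion $\sqrt{1-t}=\sum_jc_jt^j$ we
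have $|c_j|\leq1$. The operator $U=K^{3/2}\sum_jc_jJ^j$ is
symmetric, with $U^2=R_A$ and $\|U\|\leq\sqrt K$. The Leibniz rule
and (\ref{ideal}) give $\low{[J^j,R_B]}\leq
j\rho^{j-1}\low{[J,R_B]}$. Hence, by the Commutation Lemma,
\[
\low{[U,R_B]}\leq K^{3/2}(1-\rho)^{-2}\low{[J,R_B]}\leq\poly\eps.
\]
Finally,
$\ip{R_Ay}{R_By}=\ip{Uy}{R_BUy}+\ip{Uy}{[U,R_B]y}$, and the first
summand is nonnegative. \eop

\stmt{Gap Lemma}{For every formula $A$ and every $y\in H$,
\[
\lambda\ip y{R_Ay}\leq\sqrt{|A|}\,\bigl(\|y\|^2+\|R_Ay\|^2\bigr)
+\poly\eps\|Dy\|^2.
\]}

\prf For a literal $a$ put
$N_a=R_a^2-(\lambda+\lambda^{-1})R_a+I$. For an atom $p$,
\[
N_p=(\lambda-\lambda^{-1})^2(X_p^2-X_p),\qquad
N_{\neg p}=R_p^{-2}N_p.
\]
So $\low{N_a}\leq\poly\eps$, by (\ref{exact}). Let $(u,v)$ be the
drawing of $A$ of height $y$. For a cell $a$ we have
$u_a=w_aR_av_a$ and $w_ah_a=1$, whence
\[
w_a\|v_a\|^2+h_a\|u_a\|^2
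=(\lambda+\lambda^{-1})\ip{u_a}{v_a}+w_a\ip{v_a}{N_av_a}.
\]
Let $\Sigma$ be the sum of the left-hand sides over all cells. By
the Area Lemma and the Drawing Lemma,
\[
\Sigma\geq\lambda\ip y{R_Ay}-\poly\eps\|Dy\|^2.
\]

We bound $\Sigma$ from above with the Comparison Lemma. If $G$ is
$B\wedge C$, then $h_G\ip{u_B}{u_C}$ is a multiple of
$\ip{R_Bv_G}{R_Cv_G}$. If $G$ is $B\vee C$, then
$w_G\ip{v_B}{v_C}$ is a multiple of $\ip{R_{\neg B}u_G}{R_{\neg
C}u_G}$. The factors are positive and at most $\poly$. By the
Positivity Lemma and the Drawing Lemma, each of these fewer than
$s$ terms is at least $-\poly\eps\|Dy\|^2$. So
\[
\Sigma\leq\sqrt{|A|}\,\bigl(\|y\|^2+\|R_Ay\|^2\bigr)+\poly\eps\|Dy\|^2,
\]
and the lemma follows. \eop

\section{Verification and filters}

We say that a nonzero vector $y\in H$ \emph{verifies} $A$ when
\[
\lambda\ip y{R_Ay}\leq6\sqrt{|A|}\,\|y\|^2.
\]
A vector may verify neither $A$ nor $\neg A$. What it does verify,
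however, agrees exactly with the truth tables. We write $B^1$ for
$B$ and $B^0$ for $\neg B$.

\stmt{Verification Lemma}{{\rm(1)} No vector verifies both $A$ and
$\neg A$.

{\rm(2)} Let $A$ be obtained from a formula $\Phi$ by substituting
$B_1,\ldots,B_t$ for its letters, and let $\alpha\in\{0,1\}^t$
satisfy $\Phi$. If $y\neq0$ verifies every $B_i^{\alpha_i}$, then
it verifies~$A$.}

\prf (1) Otherwise the Cauchy--Schwarz inequality would give
\[
\|y\|^4\leq\ip y{R_Ay}\ip y{R_A^{-1}y}\leq36s\lambda^{-2}\|y\|^4<\|y\|^4.
\]

(2) We may assume that negation occurs in $\Phi$ only in literals,
and we use induction on $\Phi$. Every nonzero vector verifies
$\top$ and $\neg\bot$, whose ratio is $\lambda^{-1}I$. If $y$
verifies $B$ and $C$, then
\[
\sqrt{|B\wedge C|}\;\lambda\ip y{R_{B\wedge C}\,y}\leq6(|B|+|C|)\|y\|^2,
\]
so $y$ verifies $B\wedge C$. Inversion reverses the order of
positive definite operators, so $R_{B\vee C}\leq\sqrt{|B\vee
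C|/|B|}\,R_B$. Hence $y$ verifies $B\vee C$ if it verifies $B$,
and likewise if it verifies $C$. \eop

Next we construct vectors that verify prescribed formulae. Put
$Q_A=(I+R_A)^{-1}$. Then $0\leq Q_A\leq I$ and $Q_{\neg A}=I-Q_A$.
Since $\ip y{R_A'y}\geq0$ for all $y$, we have $\|Q_A\|_*\leq1$.
For an odd number $m$, to be chosen below, the \emph{filter} of
$A$ is
\[
F_A=\sum_{m/2<j\leq m}\binom mjQ_A^{\,j}\,Q_{\neg A}^{\,m-j}.
\]
By the binomial theorem,
\[
0\leq F_A\leq I,\qquad F_A+F_{\neg A}=I,\qquad\|F_A\|_*\leq2^m.
\]
An eigenvector of $R_A$ with eigenvalue greater than 2 is an
eigenvector of $Q_A$ with eigenvalue $t<1/3$. Its eigenvalue for
$F_A$ is at most $2^m(t(1-t))^{m/2}$, and hence at most
\[
\delta=(8/9)^{m/2}.
\]
We also have $[Q_A,Q_B]=Q_AQ_B[R_A,R_B]Q_BQ_A$. So the Leibniz
rule, (\ref{ideal}) and the Commutation Lemma yield
\begin{equation}\label{filters}
\low{[F_A,F_B]}\leq m^24^m\low{[Q_A,Q_B]}\leq16^m\poly\eps.
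\end{equation}

\stmt{Filter Lemma}{For every $r$ there is a constant $c$ with the
following property. If $0<\theta\leq1/2$ and $d\geq c\sqrt
s\,\log(s/\theta)$, then $m$ can be chosen so that
$\delta\leq\theta$, and so that every vector
\[
y=F_{A_1}\ldots F_{A_j}\one\quad\text{with }j\leq r\text{ and }\|y\|>\theta
\]
verifies all of $A_1,\ldots,A_j$.}

\prf Let $A$ be one of the $A_i$. We have $\|Dy\|\leq2^{rm}$. We
move $F_A$ to the front by fewer than $r$ transpositions of
adjacent factors. By (\ref{ideal}) and (\ref{filters}),
\[
y=F_Az+e,\qquad\|z\|\leq1,\qquad\|e\|\leq r\,16^m2^{rm}\poly\eps.
\]
So the projection of $y$ onto the eigenspaces of $R_A$ with
eigenvalues greater than 2 has norm at most $\delta+\|e\|$. It
follows that
\[
\|R_Ay\|^2\leq4\|y\|^2+\poly(\delta+\|e\|)^2.
\]
By the Gap Lemma there is an absolute constant $b\geq0$ such that
\[
\lambda\ip y{R_Ay}\leq5\sqrt{|A|}\,\|y\|^2
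+s^b\bigl((\delta+\|e\|)^2+4^{rm}\eps\bigr).
\]

Let $m$ be the least odd number with $\delta\leq\theta/(4s^b)$.
Then $2^m\leq(s/\theta)^{O(1)}$. With natural logarithms, the
assumption on $d$ gives
\[
\eps=e^{-d/(20\sqrt s)}\leq(\theta/s)^{c/20}.
\]
Since $s/\theta\geq4$, for $c$ large enough in terms of $r$ we
have $\|e\|\leq\theta/(4s^b)$ and $4^{rm}\eps\leq\theta^2/(2s^b)$.
The error term above is then smaller than $\theta^2$, which is
smaller than $\sqrt{|A|}\,\|y\|^2$. \eop

\section{Frege refutations and degree}

Fix a Frege system and a width $k$. Choose $r>k$ so that for every
rule the number of its premises plus the number of its letters is
smaller than $r$. For the next two lemmata, $E$ is a
pseudo-expectation for a set $\Gamma$ of width $k$, the numbers
$d$, $\theta$ and $m$ are as in the Filter Lemma, and formulae
have size at most $s$. The \emph{defect} of $A$ is
\[
\Delta(A)=\|F_{\neg A}\one\|=\|\one-F_A\one\|.
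\]

\stmt{Rule Lemma}{If $A_1,\ldots,A_j\,/\,B$ is an instance of a
rule, then
\[
\Delta(B)\leq\Delta(A_1)+\ldots+\Delta(A_j)+2^r\theta.
\]}

\prf Put $z=F_{A_1}\ldots F_{A_j}\one$. Then
\[
\one-z=\sum_iF_{A_1}\ldots F_{A_{i-1}}F_{\neg A_i}\one.
\]
Filters have norm at most 1, so $\Delta(B)\leq\sum_i\Delta(A_i)
+\|F_{\neg B}z\|$. Let $B_1,\ldots,B_t$ be the formulae
substituted for the letters of the rule. Then $F_{\neg B}z$ is the
sum over $\alpha\in\{0,1\}^t$ of the vectors
\[
y_\alpha=F_{B_1^{\alpha_1}}\ldots F_{B_t^{\alpha_t}}
F_{\neg B}F_{A_1}\ldots F_{A_j}\one.
\]
It suffices to show that $\|y_\alpha\|\leq\theta$ for every
$\alpha$.

Suppose this fails for some $\alpha$. By the Filter Lemma,
$y_\alpha$ verifies every $B_i^{\alpha_i}$, every $A_i$ and $\neg
B$. As the rule is sound, $\alpha$ falsifies one of its premises
or satisfies its conclusion. By part (2) of the Verification
Lemma, $y_\alpha$ then verifies some $\neg A_i$ or verifies $B$.
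This contradicts part (1). \eop

\stmt{Clause Lemma}{For $C\in\Gamma$ we have
$\Delta(C)\leq2^r\theta$, while $\Delta(\bot)\geq1/2$.}

\prf Let $l_1,\ldots,l_j$ be the literals of $C$. For an
assignment $\sigma$ to the letters of $C$, let
$f_\sigma\in\cP_k$ be its indicator. The vectors $f_\sigma$ of $H$
are orthogonal, and their sum is $\one$. Since $k<d$, we have
$X_pf_\sigma=\sigma(p)f_\sigma$ for every letter $p$ of $C$. So
every $F_{\neg l_i}$ multiplies $f_\sigma$ by a number in $[0,1]$.
If $\sigma$ satisfies $l_i$, then $R_{\neg l_i}f_\sigma=\lambda
f_\sigma$, and this number is at most $\delta$. If $\sigma$
falsifies $C$, then $\|f_\sigma\|^2=E(f_C)=0$. Therefore
\[
\|F_{\neg l_1}\ldots F_{\neg l_j}\one\|\leq\delta\leq\theta.
\]

Now $F_{\neg C}\one$ is the sum over $\alpha\in\{0,1\}^j$ of the
vectors $F_{\neg C}F_{l_1^{\alpha_1}}\ldots
F_{l_j^{\alpha_j}}\one$. We have just bounded the one with
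$\alpha=0$. Any other of norm greater than $\theta$ would verify
both $\neg C$ and $C$, by the Filter Lemma and part (2) of the
Verification Lemma. So $\Delta(C)\leq2^j\theta$.

Finally, $R_\bot=\lambda I$, so that
$\Delta(\bot)\geq1-\delta\geq1/2$. \eop

In the three theorems below, $\Gamma$ is a set of clauses of width
$k$ with a pseudo-expectation of order $d$, and $s\geq2$. The
implied constants depend only on $k$ and on the Frege system.

\stmt{Tree Theorem}{If $\Gamma$ has a tree-like refutation of
length $\ell$ with lines of size at most $s$, then $d=O(\sqrt
s\,\log(s\ell))$.}

\prf Put $\theta=1/(2^{r+2}\ell)$, and suppose $d\geq c\sqrt
s\,\log(s/\theta)$ for the constant $c$ of the Filter Lemma. By
induction, using the two preceding lemmata, a line whose
derivation tree has $j$ lines has defect at most $2^r\theta j$.
So $\Delta(\bot)\leq1/4$, contrary to the Clause Lemma. \eop

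\stmt{Space Theorem}{If $\Gamma$ has a refutation in space $s$
with $\ell$ steps, then $d=O(\sqrt s\,\log(s\ell))$.}

\prf We construct a tree-like refutation in another Frege system,
which depends only on the given one. A \emph{list} is a formula
$A_1\wedge(\ldots\wedge(A_j\wedge\top)\ldots)$, with $j\geq0$. The
new system has the axiom $\top\wedge\top$ and the rules
\[
\begin{array}{ll}
x\wedge(p\wedge y)\;/\;(p\wedge x)\wedge y, &
x\wedge(p\wedge y)\;/\;x\wedge(p\wedge(p\wedge y)),\\[.5ex]
(p\wedge x)\wedge y\;/\;x\wedge(p\wedge y), &
x\wedge(p\wedge y)\;/\;x\wedge y,\\[.5ex]
x\wedge(p\wedge(q\wedge y))\;/\;x\wedge(q\wedge(p\wedge y)),\quad &
x\wedge y,\;p\;/\;x\wedge(p\wedge y),
\end{array}
\]
as well as $x\wedge(\bot\wedge y)\,/\,\bot$. For every rule
$A_1,\ldots,A_j\,/\,B$ of the given system it has, with new
letters $x$ and $y$, the rule
\[
x\wedge(A_1\wedge(\ldots\wedge(A_j\wedge y)\ldots))\;/\;x\wedge(B\wedge y).
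\]

We represent the set $M_i$ by the line $\top\wedge L$, where $L$
lists the members of $M_i$. The three rules in the left column
permute $L$ arbitrarily in $O(s^2)$ steps. Those in the right
column copy the first member of $L$, delete it, and insert a
clause. To simulate an inference we bring copies of its premises
to the front, and apply the corresponding new rule. The result is
a tree-like refutation of length $O(s^2\ell)$ with lines of size
$O(s)$, to which the Tree Theorem applies. \eop

Our main result is now immediate.

\stmt{Size Theorem}{Every Frege refutation of $\Gamma$ has size
$\Omega(d^2/\log^2d)$.}

\prf A refutation of size $S$ gives a refutation in space $S$ with
at most $S$ steps, in which nothing is deleted. So $d=O(\sqrt
S\log S)$. Either $S\geq d^2$, or $\log S\leq2\log d$. \eop

\section{Tseitin contradictions and random clauses}

The sets of clauses in the Degree Theorem have size $O(n)$. The
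random ones are unsatisfiable with probability tending to 1 when,
for example, $\kappa\geq6$. Combining that theorem with the
preceding section, we obtain the bounds announced in the
introduction.

\stmt{Theorem}{Fix a Frege system. Let $\Gamma$ be a Tseitin
contradiction on an expander with $n$ edges, or a set of
$\lfloor\kappa n\rfloor$ random clauses of size 3 in $n$ letters.
The following hold, in the second case with probability tending
to~1.

{\rm(1)} Every refutation of $\Gamma$ has size
$\Omega(n^2/\log^2n)$.

{\rm(2)} Every refutation of $\Gamma$ in space $s$, and every
tree-like refutation with lines of size at most $s$, has at least
$s^{-1}\exp(\Omega(n/\sqrt s))$ steps. For $s=n^{2-\gamma}$, with
$0<\gamma<1$ fixed, this is $\exp(\Omega(n^{\gamma/2}))$.}

The bound (1) holds also for proofs of the tautology
$\neg\bigwedge\Gamma$, however it is bracketed. Indeed, with the
rules $p,q\,/\,p\wedge q$ and $p,\neg p\,/\,\bot$, a proof of size
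$S$ gives a refutation in space $S+O(n)$ with $S+O(n)$ steps. With
balanced brackets, counting subformulae gives no more than order
$n\log n$ here.

For Tseitin contradictions the exponent 2 cannot be improved. In
the next proposition the system is assumed to be implicationally
complete. Such a system simulates every fixed rule with a constant
factor in size.

\stmt{Proposition}{The Tseitin contradictions on connected graphs
of bounded degree with $n$ edges have Frege refutations of size
$O(n^2\log n)$.}

\prf We abbreviate $(A\wedge\neg B)\vee(\neg A\wedge B)$ by
$A\oplus B$. Place the edges at leaves of a complete binary tree
with fewer than $2n$ leaves. For a set $U$ of edges and a node
$t$, let $U_t$ be the part of $U$ below $t$. The formula
$\pi_t(U)$ is $\bot$ if $U_t$ is empty. Otherwise it is the letter
at $t$ if $t$ is a leaf, and $\pi_{t_0}(U)\oplus\pi_{t_1}(U)$ if
$t$ has the children $t_0$ and $t_1$. For $t$ of height $i$ and
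$U_t$ nonempty, induction gives $|\pi_t(U)|\leq(3\cdot2^i-2)|U_t|$.
We express that the sum of $U$ is odd or even by $\pi(U)$ or
$\neg\pi(U)$, where $\pi$ is taken at the root.

The equation of a vertex is derived from its clauses in size
$O(n)$, by evaluating the formulae $\pi_t$ from the leaves upwards
under each of the boundedly many assignments to its edges. For
sets $U$ and $V$ with symmetric difference $W$, the formula
\[
\neg\bigl(\pi_t(W)\oplus(\pi_t(U)\oplus\pi_t(V))\bigr)
\]
follows from the same formulae for the children of $t$ by one of
finitely many fixed rules. If $t$ is a leaf, or if $U_t$ and $V_t$
are empty, it is a tautology of bounded size. So two equations can
be added in size $O(n(|U|+|V|)+1)$.

We add up the equations of all the vertices in $O(\log n)$ rounds
of pairwise additions. In every round the sets involved have at
most $2n$ members altogether, so a round costs $O(n^2)$. The last
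equation is $\pi(\emptyset)$, which is $\bot$. \eop

If $\oplus$ is primitive, then $\pi_t(U)$ has size $O(1+|U_t|\log
n)$, and the same refutation has size $O(n\log^3n)$. So our
assumption on the connectives cannot be dropped from the Size
Theorem. The size $O(n\log^3n)$ is attained also when the formulae
$\pi_t(U)$ are abbreviated by new letters. Hence extended Frege
systems have an almost quadratic speed-up over our Frege systems
on clauses of bounded width.

Two questions are left open. We do not know whether part (2) of
the Theorem holds for refutations that are not tree-like when only
the size of single lines is bounded; the defects of the Rule Lemma
may then double at every step. We also do not know how to pass the
exponent 2. The Size Theorem cannot do so, since a
pseudo-expectation for an unsatisfiable set of clauses has order
smaller than the number of letters.

\end{document}
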